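\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\title{Universal near-minimaxity of the ``$u,v$'' method\\ for sums of random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robbins' ``$u,v$'' method estimates a sum $\sum_i u(X_i,\theta_i)$ of observable and latent variables by a statistic $\sum_i v(X_i)$, where $v$ solves an unbiasedness equation. That equation often has no solution, and the method is therefore regarded as narrow. We prove that, once approximate solutions are allowed, it is minimax up to universal constants for every kernel, every utility function, every convex class of priors and every sample size. This holds for error probabilities at every confidence level and for every $L^p$ loss, with no compactness, continuity or moment assumption. In root mean squared error the constant is $2$. For bounded utilities we obtain intervals with finite-sample coverage and optimal length, in the worst case or at any prescribed prior. We also prove a converse to Robbins' construction: the minimax squared error is $O(n)$ if and only if his equation has a solution of bounded variance, and the least such variance is the exact constant. As applications, we determine the minimax risk and regret, up to constants, for every bounded utility in Poisson mixtures on a bounded interval, and we find their exact asymptotics for four standard sums. Finally, in Gaussian mixtures on the line, no estimate of the prior gives comparable guarantees for all utilities by plug-in.
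\end{abstract}

\section{Introduction}

\subsection{Problem setting}

A population consists of $n$ units. Unit $i$ has a latent parameter $\theta_i$ and produces one observation $X_i$, whose density $k(\cdot\mid\theta_i)$ with respect to a $\sigma$-finite measure $\lambda$ has a known form. The target is
\begin{equation}\label{eq:sum}
S_n=\sum_{i=1}^n u(X_i,\theta_i)
\end{equation}
for a given utility function $u$. In \citet{Rob77} the units are motorists, $X_i$ counts accidents and $\theta_i$ is an accident rate. The utility $\theta I(x\le\kappa)$ then gives the total intensity of the drivers with a good record, and $I(x>\theta)$ counts the drivers who had an unlucky year. \citet{Zha05} describes uses of \eqref{eq:sum} in clinical trials, species sampling, disclosure control and networks.

We ask how accurately $S_n$ can be estimated for general $k$ and $u$, which estimates attain this accuracy, and how short a valid interval for $S_n$ can be.

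\subsection{Background on empirical Bayes}

In the empirical Bayes (EB) model the $\theta_i$'s are i.i.d.\ from an unknown prior $G$. An oracle who knows $G$ would report
\[
\hat S_n(G)=\sum_{i=1}^n u_G(X_i),\qquad u_G(x)=\E_G[u(X,\theta)\mid X=x].
\]
There are two nonparametric ways to proceed without the oracle. The ``$u,v$'' method of \citet{Rob88} reports $\sum_i v(X_i)$, where
\begin{equation}\label{eq:uv}
\int\{v(x)-u(x,\theta)\}\,k(x\mid\theta)\,\lambda(\dd x)=0\qquad\text{for all }\theta\in\Theta .
\end{equation}
It is asymptotically efficient under regularity conditions \citep{RZ00,Zha05}. However, \eqref{eq:uv} is unsolvable for utilities as simple as $I(x>\theta)$ with the Poisson kernel.

The other way is $g$-modeling \citep{Efr14}, which reports $\hat S_n(\hat G)$ for an estimate $\hat G$ of the prior. Motivated by the limited scope of \eqref{eq:uv}, \citet{FF26} take $\hat G$ from Newton's algorithm. They prove consistency for a wide class of utilities and a rate on finite grids, and they give credible intervals whose frequentist coverage they leave open. For the Poisson kernel, \citet{FFJ26} take $\hat G$ from minimum-distance methods and bound the regret for the two sums above. They ask which structural properties of $u$ determine the minimax regret in general, and for procedures adapted to those properties.

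\subsection{Preview of our contributions}

Call an estimate \emph{separable} if it has the form $\sum_i v_i(X_i)$, whether or not \eqref{eq:uv} holds. Our main result, Theorem~\ref{th:main}, converts an arbitrary estimate of $S_n$ into a separable one with the same worst-case performance up to universal constants. It requires only that the model be convex and dominated. The units may have different kernels and utilities, and $S_n$ need not have a mean. Thus the limited scope of the ``$u,v$'' method is due to the demand for exact unbiasedness, and not to the form of the estimate.

The same arguments give intervals with finite-sample coverage and optimal length (Theorem~\ref{th:int} and Proposition~\ref{prp:int}). They also show that, when the prior is unrestricted, the problem is no easier for i.i.d.\ parameters than for arbitrary constants, up to universal factors (Proposition~\ref{prp:comp}).

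For large samples the constants become exact in two regimes. Theorem~\ref{th:asy} shows that root-$n$ estimation is possible only if \eqref{eq:uv} is solvable, and that separable estimates are asymptotically exactly minimax whenever the rate is nearly parametric or logarithmic. Theorems~\ref{th:reg} and~\ref{th:poi} answer the question of \citet{FFJ26} for bounded utilities and priors on $[0,h]$. In particular, the exponent of the minimax regret is fixed by the order of $\theta\mapsto\E_\theta u(X,\theta)$ as an entire function. Proposition~\ref{prp:g} shows that $g$-modeling has no universal guarantee of this kind.

\subsection{Related work}

The closest results concern a \emph{nonrandom} linear functional on a convex model. \citet{DL91} relate its minimax risk to a Hellinger modulus, and \citet{Don94} proves that affine estimates are nearly minimax in Gaussian noise. \citet{JN09} obtain such a result for confidence intervals in a class of finite-dimensional exponential families. \citet{PW19} show, under compactness and continuity conditions, that separable estimates of $\int\psi\,\dd G$ are minimax up to universal constants, and they give an extension to $\sum_i\psi(\theta_i)$ with constant $\theta_i$'s. See also \citet{VV11} for properties of discrete distributions, \citet{IW22} for affine intervals in EB analysis, and \citet{CL04} and \citet{AK18} for intervals that are short on a prescribed subclass in Gaussian models.

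For bounded $u$ one has $S_n=n\E_Gu+O_\PP(\sqrt n)$. Where it applies, the theorem of \citet{PW19} therefore gives the order of the squared-error risk up to an additive term $O(n)$. This reduction loses the root-$n$ constant, and it can fail entirely for unbounded utilities. With the Gaussian kernel and $u=\theta$, for instance, $\sum_iX_i$ has risk $n$ under every prior, whereas the prior mean has infinite minimax risk. We therefore work with the random target itself.

The use of a minimax theorem follows the works above, and the exponential criterion in Lemma~\ref{lem:cal} is adapted from \citet{JN09}. To handle the random target we add three arguments. A symmetrization isolates large latent values, in the manner of \citet[Chapter 6]{LT91}. A coupling compares two tilted latent sums that share the same data. Finally, the projection of \citet{Haj68} is averaged along a segment of the model.

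\subsection{Organization of the paper}

Section~\ref{sec2} states the finite-sample results and Section~\ref{sec3} their large-sample consequences. Section~\ref{sec4} treats the Poisson and Gaussian kernels. Section~\ref{sec5} discusses $g$-modeling and the limits of our results. All proofs are in the Appendix.

\section{Separable estimates for sums of random variables}\label{sec2}

\subsection{Preliminaries and modeling assumptions}

It is convenient to forget the latent parameter and keep only the summand. Let $(X_i,Y_i)$, $i=1,\dots,n$, be independent pairs. Here $X_i$ is observed and lies in a measurable space, while $Y_i\in\R$ is not observed. We write $P_i$ for the law of $(X_i,Y_i)$ and $P=(P_1,\dots,P_n)$, and we use $\PP_P$ and $\E_P$ for the product law. The target is $S_n=\sum_iY_i$. The vector $P$ belongs to a nonempty class $\cP$ such that:
\begin{itemize}
\item[$(\mathcal A1)$] $\cP$ is convex: if $P,Q\in\cP$ and $t\in[0,1]$, then $((1-t)P_i+tQ_i)_{i\le n}\in\cP$.
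\item[$(\mathcal A2)$] For each $i$, the laws of $X_i$ under $P\in\cP$ are dominated by one $\sigma$-finite measure $\lambda_i$.
\end{itemize}
The class is \emph{homogeneous} if $P_1=\dots=P_n$ for all $P\in\cP$.

The EB model with $G$ in a convex class $\cG$ is the homogeneous case $Y_i=u(X_i,\theta_i)$. The class $\cG$ may be defined by support, moment, tail or smoothness bounds, and $\Theta$ may have any dimension. The assumptions also cover kernels and utilities that vary with $i$, unit-specific priors tied by convex constraints, and summands that involve future observations.

An estimate is a real measurable function of $X_{1:n}$. For real measurable functions $v=(v_1,\dots,v_n)$ we set $\hat S_n^v=\sum_iv_i(X_i)$. In this section $C$ denotes a universal constant.

\subsection{Minimax properties}

\begin{thm}\label{th:main}
Assume $(\mathcal A1)$--$(\mathcal A2)$, and let $\hat S$ be any estimate.
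\begin{itemize}
\item[i)] Let $s>0$ and $0<\alpha\le1/50$. If $\sup_{P\in\cP}\PP_P(|\hat S-S_n|>s)\le\alpha$, then for some $v$
\[
\sup_{P\in\cP}\PP_P(|\hat S_n^v-S_n|>Cs)\le11\alpha .
\]
\item[ii)] Let $r>0$ and $1\le p<\infty$. If $\sup_{P\in\cP}\E_P|\hat S-S_n|^p\le r^p$, then for some $v$
\[
\sup_{P\in\cP}\E_P|\hat S_n^v-S_n|^p\le(Cr)^p .
\]
\item[iii)] For $p=2$, part ii) holds with $C=2$.
\end{itemize}
If $\cP$ is homogeneous, one can take $v_1=\dots=v_n$ in each part.
\end{thm}

Parts i) and ii) are proved in Appendix~\ref{app:main}. Part iii) is a case of the following trade-off between bias and variance, which is also the source of the exact constants in Section~\ref{sec3}.

\begin{prp}\label{prp:trade}
Assume $(\mathcal A1)$--$(\mathcal A2)$, and suppose that some estimate satisfies $\sup_{P\in\cP}\E_P(\hat S-S_n)^2\le r^2$ with $r>0$. For every $\eta\in(0,1]$ and $M>0$ there is $v$ such that, for all $P\in\cP$,
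\[
\frac{|\E_P(\hat S^v_n-S_n)|}{r}+M\,\frac{\Var_P(\hat S^v_n-S_n)}{r^2}\le\frac1\eta+M\Big(\frac{\arcsin\eta}{\eta}\Big)^2 .
\]
If $\cP$ is homogeneous, one can take $v_1=\dots=v_n$.
\end{prp}

The proof is in Appendix~\ref{app:trade}. A guarantee that holds for all constant $\theta_1,\dots,\theta_n$ holds for i.i.d.\ parameters, by averaging. The next proposition, proved in Appendix~\ref{app:int}, is a converse. We say that the parameters are \emph{chosen sequentially} if $X_i$ has density $k(\cdot\mid\theta_i)$ conditionally on $\theta_{1:i}$ and $X_{1:i-1}$. Each $\theta_i$ may then depend on the past in any way.

\begin{prp}\label{prp:comp}
In the EB model with $\cG$ the class of all priors on $\Theta$, the estimates in Theorem~\ref{th:main} can be chosen so that their bounds also hold for all constant $\theta_1,\dots,\theta_n\in\Theta$. The bound in part i) then also holds for parameters chosen sequentially.
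\end{prp}

\subsection{Intervals with frequentist coverage}

An interval $J=J(X_{1:n})$ is \emph{honest} at level $1-\alpha$ if $\PP_P(S_n\in J)\ge1-\alpha$ for all $P\in\cP$. An honest interval may be much shorter at some laws than in the worst case. Separable endpoints can match any such gain on a prescribed convex subclass.

\begin{thm}\label{th:int}
Assume $(\mathcal A1)$--$(\mathcal A2)$ and $|Y_i|\le B$ for all $i$. Let $\cP_0\subseteq\cP$ be nonempty and convex, $s>0$ and $0<\alpha\le1/8$. Suppose that some interval is honest at level $1-\alpha$ and has length at most $s$ with probability at least $1-\alpha$ under each $Q\in\cP_0$. Then there are $v,w$ such that $[\hat S_n^w,\hat S_n^v]$ is honest at level $1-\alpha$ and has length at most $C(s+B)$ with probability at least $1-\alpha$ under each $Q\in\cP_0$.
\end{thm}

The subclass may consist of a single prior, such as a quasi-Bayes fit to earlier data. Coverage does not depend on the quality of that fit. For worst-case length over all priors, the interval is given by an explicit program. For $\tau>0$ let
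\begin{equation}\label{eq:H}
H(v,\tau)=\frac1\tau\Big\{\log\frac2\alpha+n\sup_{\theta\in\Theta}\max_{\pm}\log\E_\theta\, e^{\pm\tau\{v(X)-u(X,\theta)\}}\Big\}.
\end{equation}
This function is jointly convex in $(v,1/\tau)$, and it involves a single observation.

\begin{prp}\label{prp:int}
For any $v$ and $\tau$, and for parameters chosen sequentially, the interval $\sum_iv(X_i)\pm H(v,\tau)$ covers $S_n$ with probability at least $1-\alpha$. If $|u|\le B$, $\alpha\le1/4$, $s>0$, and some estimate satisfies $\PP_G(|\hat S-S_n|>s)\le\alpha$ for all priors $G$, then $\inf_{v,\tau}H(v,\tau)\le C(s+B)$.
\end{prp}

Both results are proved in Appendix~\ref{app:int}.

\section{Large-sample guarantees}\label{sec3}

\subsection{A converse to the ``$u,v$'' method}

Consider the EB model with a fixed convex class $\cG$. Let
\[
R_n=\inf_{\hat S}\sup_{G\in\cG}\E_G(\hat S-S_n)^2,
\]
and let $R_n^{u,v}$ be the same infimum over estimates $\sum_iv(X_i)$. Theorem~\ref{th:main} gives $R_n\le R_n^{u,v}\le4R_n$.

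To exclude trivial cases we assume, here and in Section~\ref{sec4}, that $R_1<\infty$ and that $u(X,\theta)$ fails to be a function of $X$ under some $G\in\cG$. Then $cn\le R_n\le n^2R_1$ for some $c>0$, the lower bound being the risk of the oracle. Set
\[
b(v)=\sup_{G\in\cG}|\E_G(v-u)|,\qquad \sigma^2(v)=\sup_{G\in\cG}\Var_G(v-u),
\]
where $v-u$ stands for $v(X)-u(X,\theta)$ and undefined moments count as $+\infty$. If $\cG$ contains all priors, the condition $b(v)=0$ is equation \eqref{eq:uv}.

\begin{thm}\label{th:asy}
As $n\to\infty$,
\begin{itemize}
\item[i)] $R_n/n\to\sigma_*^2:=\inf\{\sigma^2(v):b(v)=0\}\in(0,+\infty]$;
\item[ii)] $\sqrt{R_n}/n\to b_*:=\inf\{b(v):\sigma^2(v)<\infty\}$;
\item[iii)] if $R_n/n$ or $R_n/n^2$ is slowly varying, then $R_n^{u,v}/R_n\to1$.
\end{itemize}
\end{thm}

Part i) places no regularity condition on the model or on the competing estimates. In this it differs from the information bounds of \citet{vdV91} and \citet{Zha05}, which concern regular estimates at a fixed prior.

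\subsection{Regret}

The minimax regret is
\[
\mathrm{Reg}_n=\inf_{\hat S}\sup_{G\in\cG}\E_G\{\hat S-\hat S_n(G)\}^2,
\]
where $\hat S$ uses $X_{1:n}$ only. We will need the following completeness condition.
\begin{itemize}
\item[$(\mathcal A3)$] There is a prior $G_1$ such that, if $\E_{G_1}f(X)^2<\infty$ and $\E_\theta f(X)=0$ for $G_1$-a.e.\ $\theta$, then $f=0$ $\lambda$-a.e.
\end{itemize}
It holds for the Poisson and Gaussian kernels when $\Theta$ contains an interval, with $G_1$ uniform on that interval.

\begin{thm}\label{th:reg}
We have $\mathrm{Reg}_n/R_n\to1$ if $\sigma_*^2=\infty$. The same holds if $u$ is bounded, $\cG$ is the class of all priors, and $(\mathcal A3)$ is satisfied.
\end{thm}

Theorems~\ref{th:asy} and~\ref{th:reg} are proved in Appendix~\ref{app:asy}.

\section{Examples with Poisson and Gaussian kernels}\label{sec4}

\subsection{General utilities with Poisson kernel}

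Let $k$ be the Poisson kernel, let $\cG$ be the class of all priors on $[0,h]$ with $h>0$, and put $\bar u(\theta)=\E_\theta u(X,\theta)$. We write $\|\cdot\|_\infty$ for the supremum norm on $[0,h]$. For entire functions $\psi$ that are real on the real line, define
\[
\|\psi\|_h^2=\sum_{j\ge1}\frac{h^j}{j!}\,\psi^{(j)}(h)^2,\qquad
K_n=\inf_\psi\big\{n\|\bar u-\psi\|_\infty+\sqrt n\,\|\psi\|_h\big\}.
\]

\begin{thm}\label{th:poi}
For every bounded $u$, $\mathrm{Reg}_n\sim R_n\asymp n+K_n^2$. Moreover:
\begin{itemize}
\item[i)] $R_n=O(n)$ if and only if $\bar u$ extends to an entire function with $\|\bar u\|_h<\infty$;
\item[ii)] if $\rho$ is the order of the entire extension of $\bar u$, with $\rho=\infty$ when there is none, then
\[
\limsup_{n\to\infty}\frac{\log R_n}{\log n}=2-\min\Big\{1,\frac2\rho\Big\};
\]
\item[iii)] $\sqrt{R_n}/n$ tends to the uniform distance from $\bar u$ to the continuous functions on $[0,h]$.
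\end{itemize}
\end{thm}

The proof, in Appendix~\ref{app:poi}, uses polynomial approximation, as is customary for nonsmooth functionals since \citet{LNS99}.

\subsection{Four standard sums}

The following sums come from \citet[Sections 2.3 and 2.4]{Zha05} and are the test cases of \citet{FF26}.

\begin{prp}\label{prp:four}
Let $\cG$ be the class of all priors on $[0,h]$, $h\ge1$, for the Poisson kernel, with $\kappa$ a nonnegative integer. Let it be the class of all priors on $\R$ for the Gaussian kernel of unit variance, with $\kappa\in\R$. Then $R_n$, $R_n^{u,v}$ and $\mathrm{Reg}_n$ are all asymptotically equivalent to the last column below.
\[
\begin{array}{lll}
\text{Kernel}\quad&u(x,\theta)&\text{Minimax risk and regret}\\ \hline
\rule{0pt}{14pt}\text{Poisson}&\theta I(x\le\kappa)\quad&n\max_{\theta\le h}\{\theta\,\PP_\theta(X\le\kappa)+\theta^2\,\PP_\theta(X=\kappa)\}\\[2pt]
\text{Poisson}&I(x>\theta)&n^2/(4e^2)\\[2pt]
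\text{Gaussian}&\theta I(x\le\kappa)&n\sqrt{\log n}\,/\sqrt{2\pi^3}\\[2pt]
\text{Gaussian}&I(x>\theta)&n/4
\end{array}
\]
\end{prp}

The proof is in Appendix~\ref{app:four}. The second row shows that this sum has no uniformly consistent estimate. In the third row \eqref{eq:uv} has no solution of bounded variance, and an asymptotically minimax estimate is given by
\begin{equation}\label{eq:sinc}
v(x)=xI(x\le\kappa)+\frac{\sin\{(x-\kappa)\sqrt{\log n}\}}{\pi(x-\kappa)} .
\end{equation}
The factor $\sqrt{\log n}$ is the one found by \citet{Kim14} for the estimation of normal mixture densities.

\section{Discussion and concluding remarks}\label{sec5}

\subsection{Comparison with $g$-modeling}

Our estimates are tailored to $u$, whereas $g$-modeling fits one prior for all utilities. This convenience can cost a factor of order $n$ in the risk, even when \eqref{eq:uv} is solvable.

\begin{prp}\label{prp:g}
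Consider the Gaussian kernel of unit variance on $\Theta=\R$. For every $n$ and every estimate $\hat G=\hat G(X_{1:n})$ of the prior, there are a utility $u$ with $|u|\le1$ and a prior $G$ such that
\[
\E_G\{\hat S_n(\hat G)-S_n\}^2\ge e^{-9}n^2/9,
\]
although \eqref{eq:uv} has a solution whose estimate has risk at most $n$ under every prior.
\end{prp}

The proof is in Appendix~\ref{app:g}. The result applies to Newton's algorithm, to nonparametric maximum likelihood and to Bayesian estimates of $G$. It uses widely spread priors, and it says nothing against $g$-modeling on a fixed compact $\Theta$.

\subsection{Further directions}

Convexity cannot be dropped. If $X_i\sim N(\theta,1)$ and $Y_i=\theta$ for one common $\theta\in\{0,1\}$, then the minimax risk is exponentially small, whereas separable estimates have risk at least of order $n$ by the Chapman--Robbins inequality.

Several questions remain. The constant $C$ given by our proofs is large, although the coverage of \eqref{eq:H} does not depend on it. We do not know the best constant in Theorem~\ref{th:main} iii), nor how far the factor $11$ can be reduced. The function $v$ depends on the loss and on the confidence level. Finally, Theorem~\ref{th:int} treats one prescribed subclass at a time, and we have not characterized the kernels for which a single interval is optimal at all priors.

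\appendix

\section{Proofs of Section \ref{sec2}}

We may assume that each $\lambda_i$ is a probability measure. We use the following minimax theorem \citep{Fan53}. Let $\mathcal K$ be a compact convex subset of a Hausdorff topological vector space, and let $\mathcal L$ be a convex set. If $f:\mathcal K\times\mathcal L\to\R$ is convex and lower semicontinuous in its first argument and concave in its second, then $\min_{\mathcal K}\sup_{\mathcal L}f=\sup_{\mathcal L}\min_{\mathcal K}f$.

\subsection{Proof of Theorem \ref{th:main}, parts i) and ii)}\label{app:main}

The first lemma locates each summand roughly. The second corrects the total of the bounded residuals.

Under $P$, let $Y_i'$ be a conditionally independent copy of $Y_i$ given $X_i$, with the triples $(X_i,Y_i,Y_i')$ independent over $i$. Set $Z_i=Y_i-Y_i'$.

\begin{lem}\label{lem:pilot}
Let $s>0$ and let $\ell:[0,\infty)\to[0,\infty)$ be nondecreasing. Suppose that $\sum_i\E_P\ell(|Z_i|+s)\le c$ for all $P\in\cP$. Then there are measurable $m_1,\dots,m_n$ such that
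\[
\sum_i\E_P\,\ell(|Y_i-m_i(X_i)|)\le2c\qquad\text{for all }P\in\cP.
\]
They can be taken equal if $\cP$ is homogeneous.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the set of arrays $w=(w_{ij})_{i\le n,\,j\in\mathbb Z}$ with $w_{ij}\in L^\infty(\lambda_i)$, $w_{ij}\ge0$ and $\sum_jw_{ij}\le1$. It is convex, and compact for the product of the weak-$*$ topologies. We read $w_{ij}(x)$ as the probability of guessing $js$ for $Y_i$ when $X_i=x$, and we place the missing mass at $+\infty$. For $T>0$ put $\ell_T(t)=\ell(\min\{t,T\})$ and
\[
f_T(w,P)=\sum_i\E_P\Big[\ell(T)-\sum_jw_{ij}(X_i)\{\ell(T)-\ell_T(|Y_i-js|)\}\Big].
\]
This is the total risk of the randomized guesses under the loss $\ell_T$. It is nondecreasing in $T$ and affine in each of $w$ and $P$.

It is also continuous in $w$. Indeed, by $(\mathcal A2)$ each term integrates $w_{ij}$ against a function in $L^1(\lambda_i)$, and the series converges uniformly because $\sum_j\PP_P(|Y_i-js|<T)<\infty$.

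For a given $P$, the guess $s\lfloor Y_i'/s\rfloor$ has $f_T\le c$. By the minimax theorem, the compact sets $\{w:\sup_Pf_T(w,P)\le c\}$ are nonempty. They decrease with $T$, so they have a common point $w$.

Let $m_i(x)=js$, where $j$ is the least integer with $\sum_{l\le j}w_{il}(x)\ge1/2$, and let $m_i(x)=0$ if there is no such integer. For any $y$, with probability at least $1/2$ the randomized guess is at least as far from $y$ as $m_i(x)$ is. Hence
\[
\sum_i\E_P\ell_T(|Y_i-m_i(X_i)|)\le2f_T(w,P)\le2c,
\]
and we let $T\to\infty$. In the homogeneous case, the whole argument applies to arrays that do not depend on $i$.
\end{proof}

\begin{lem}\label{lem:cal}
There is a universal $c_1>0$ with the following property. Let $s>0$, $0<\beta\le1/4$ and $|Y_i|\le s$, and let $\cP_0\subseteq\cP$ be nonempty and convex. Suppose that an interval $J=J(X_{1:n})$, of length $|J|$, satisfies
\[
\PP_P(S_n\notin J)\le\beta\quad(P\in\cP),\qquad \PP_Q(S_n\notin J\text{ or }|J|>s)\le\beta\quad(Q\in\cP_0).
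\]
Put $\tau=c_1s^{-1}\log(1/\beta)$. Then there are bounded $v_1,\dots,v_n$ such that
\[
\E_Pe^{\tau(S_n-\hat S_n^v)}\le1\quad(P\in\cP),\qquad \E_Qe^{\tau(\hat S_n^v-S_n)}\le4/\beta\quad(Q\in\cP_0).
\]
They can be taken equal if $\cP$ is homogeneous.
\end{lem}

\begin{proof}
Write $\mathrm{kl}(a,b)$ for the Kullback--Leibler divergence between Bernoulli laws. The ratio $\mathrm{kl}(2/5,\beta)/\log(1/\beta)$ is continuous and positive on $(0,1/4]$, and it tends to $2/5$ at zero. Its infimum $c_0$ therefore lies in $(0,1)$. Set $L=c_0\log(1/\beta)$ and $c_1=c_0/102$, so that $\tau=L/(102s)$.

Fix $P\in\cP$ and $Q\in\cP_0$. Define $a_i$ and $b_i$ by integrating out $y$:
\[
a_i(x)\lambda_i(\dd x)=\int_y e^{\tau y}P_i(\dd x,\dd y),\qquad b_i(x)\lambda_i(\dd x)=\int_y e^{-\tau y}Q_i(\dd x,\dd y).
\]
Let $\rho_i=\int\sqrt{a_ib_i}\,\dd\lambda_i$. We first prove that
\begin{equation}\label{eq:rho}
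\prod_i\rho_i\le e^{L/2}.
\end{equation}

\emph{Step 1: two tilted laws with the same data.} We may suppose that all $\rho_i>0$. Define probability measures by
\[
\frac{\dd P_i^*}{\dd P_i}(x,y)=\frac{e^{\tau y}}{\rho_i}\sqrt{\frac{b_i(x)}{a_i(x)}},\qquad
\frac{\dd Q_i^*}{\dd Q_i}(x,y)=\frac{e^{-\tau y}}{\rho_i}\sqrt{\frac{a_i(x)}{b_i(x)}} .
\]
Under both, $X_i$ has density $\sqrt{a_ib_i}/\rho_i$. The function $\log(a_i/b_i)$ is integrable under this density, since $\sqrt{ab}\,|\log(a/b)|\le2(a+b)$. Its contributions cancel when the two divergences are added, so
\begin{equation}\label{eq:K}
K:=\sum_i\{\KL(P_i^*\|P_i)+\KL(Q_i^*\|Q_i)\}=\tau\Delta-2\sum_i\log\rho_i,
\end{equation}
where $\Delta=\E_{P^*}S_n-\E_{Q^*}S_n$.

\emph{Step 2: coupling.} Let $t=L/\max\{L,K\}$ and
\[
P_i^t=(1-t)Q_i+tP_i^*,\qquad Q_i^t=(1-t)Q_i+tQ_i^* .
\]
The divergence is jointly convex and additive over products. Hence the product law $P^t$ has divergence at most $tK\le L$ from the product law of $(1-t)Q+tP\in\cP$. Likewise $Q^t$ has divergence at most $L$ from $Q$. Since $L\le\mathrm{kl}(2/5,\beta)$, data processing gives
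\[
\PP_{P^t}(S_n\notin J)\le2/5,\qquad\PP_{Q^t}(S_n\notin J\text{ or }|J|>s)\le2/5 .
\]
The laws $P_i^t$ and $Q_i^t$ have the same first marginal. We can therefore construct independent triples $(X_i,Y_i^+,Y_i^-)$ with $(X_i,Y_i^+)\sim P_i^t$ and $(X_i,Y_i^-)\sim Q_i^t$. With probability at least $1/5$, both latent sums lie in the same interval $J$ and $|J|\le s$. Thus $W=\sum_i(Y_i^+-Y_i^-)$ satisfies
\[
\PP(|W|\le s)\ge1/5,\qquad\E W=t\Delta .
\]
Let $\omega^2=\Var W$. The centered summands of $W$ are bounded by $4s$. If $\omega>0$, the Berry--Esseen inequality for independent summands, which holds with constant $1$, gives
\[
\frac15\le\frac{2s}{\omega\sqrt{2\pi}}+\frac{8s}{\omega}\le\frac{9s}\omega .
\]
So $\omega\le45s$ in all cases, and Chebyshev's inequality gives $t\Delta\le s+\sqrt5\,\omega\le102s$. It follows that $\tau\Delta\le L/t=\max\{L,K\}$. With \eqref{eq:K}, this proves \eqref{eq:rho}.

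\emph{Step 3: one rule for all laws.} Define
\[
\Phi(v;P,Q)=\sum_i\log\E_Pe^{\tau\{Y_i-v_i(X_i)\}}+\sum_i\log\E_Qe^{\tau\{v_i(X_i)-Y_i\}} .
\]
For $\varepsilon\in(0,1)$ take
\[
v_i=\frac1{2\tau}\log\frac{a_i+\varepsilon b_i}{b_i+\varepsilon a_i},
\]
with $v_i=0$ where $a_i=b_i=0$. Then $|v_i|\le(2\tau)^{-1}\log(1/\varepsilon)$, and each of the two expectations with index $i$ is at most
\[
\int\sqrt{(a_i+\varepsilon b_i)(b_i+\varepsilon a_i)}\,\dd\lambda_i\le\rho_i+\sqrt\varepsilon\int(a_i+b_i)\,\dd\lambda_i\le\rho_i+2\sqrt\varepsilon\,e^{\tau s}.
\]
Since $\rho_i\le e^{\tau s}$, we can choose $\varepsilon$, depending only on $n$ and $\tau s$, so that the product of these bounds is at most $1+\prod_i\rho_i\le2e^{L/2}$. Hence $\Phi(v;P,Q)\le L+\log4$.

The set of all $v$ obeying the above uniform bound is convex and weakly compact in $\prod_iL^2(\lambda_i)$. On it, $\Phi$ is convex in $v$ by H\"older's inequality and norm continuous by $(\mathcal A2)$, hence weakly lower semicontinuous. It is concave in $(P,Q)\in\cP\times\cP_0$. The minimax theorem yields a single $v$ with
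\[
\sup_{P,Q}\Phi(v;P,Q)\le L+\log4\le\log(4/\beta).
\]
Add a common constant to all $v_i$ so that the supremum over $P$ of the first sum is zero. This leaves $\Phi$ unchanged and gives both claims. In the homogeneous case the functions built from $(P,Q)$ do not depend on $i$, so we may restrict to $v_1=\dots=v_n$ throughout.
\end{proof}

\begin{proof}[Proof of part i)]
Since $(X_i,Y_i')_{i\le n}$ has the same law as $(X_i,Y_i)_{i\le n}$, we have $\PP_P(|\sum_iZ_i|>2s)\le2\alpha$. The $Z_i$'s are independent and symmetric, so L\'evy's inequality \citep[Proposition 2.3]{LT91} gives
\[
\PP_P\Big(\max_i|Z_i|>t\Big)\le2\,\PP_P\Big(\Big|\sum_iZ_i\Big|>t\Big).
\]
For $t\ge2s$ the right side is at most $4\alpha\le1/5$. Combining this with $\prod_i(1-q_i)\le(1+\sum_iq_i)^{-1}$ for $q_i=\PP_P(|Z_i|>t)$, we get
\begin{equation}\label{eq:levy}
\sum_i\PP_P(|Z_i|>t)\le\frac52\,\PP_P\Big(\Big|\sum_iZ_i\Big|>t\Big),\qquad t\ge2s .
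\end{equation}
Lemma~\ref{lem:pilot} therefore applies with $\ell(t)=I(t>3s)$ and $c=5\alpha$. With the resulting $m_i$, write
\[
Y_i=m_i(X_i)+\tilde Y_i+W_i,\qquad W_i=\{Y_i-m_i(X_i)\}\,I(|Y_i-m_i(X_i)|>3s).
\]
Then $|\tilde Y_i|\le3s$ and $\sum_i\PP_P(W_i\ne0)\le10\alpha$.

The laws of the pairs $(X_i,\tilde Y_i)$ again satisfy $(\mathcal A1)$--$(\mathcal A2)$. The interval $\hat S-\sum_im_i(X_i)\pm s$ misses $\sum_i\tilde Y_i$ with probability at most $\beta=11\alpha<1/4$. Apply Lemma~\ref{lem:cal} to this model, with $3s$ in place of $s$ and with $\cP_0$ the whole class. We obtain $\tilde v$ such that, for all $P\in\cP$ and $z>0$,
\begin{equation}\label{eq:tail}
\PP_P\Big(\Big|\sum_i\{\tilde v_i(X_i)-\tilde Y_i\}\Big|>z\Big)\le\frac5\beta e^{-\tau z},\qquad\tau=\frac{c_1\log(1/\beta)}{3s}.
\end{equation}
At $z=15s/c_1$ the right side equals $5\beta^4\le\alpha$. The functions $v_i=m_i+\tilde v_i$ prove the claim.
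\end{proof}

\begin{proof}[Proof of part ii)]
By Markov's inequality, the hypothesis of part i) holds with $s=50r$ and $\alpha=50^{-p}$. Integrating \eqref{eq:levy} gives
\[
\sum_i\E_P|Z_i|^pI(|Z_i|>2s)\le\frac52\,\E_P\Big|\sum_iZ_i\Big|^p\le\frac52(2r)^p .
\]
Lemma~\ref{lem:pilot} now applies with $\ell(t)=t^pI(t>3s)$ and $c=\frac52(3r)^p$. Decompose $Y_i$ as above, using the new $m_i$. Then
\[
\sum_i\E_P|W_i|^p\le5(3r)^p,\qquad\sum_i\PP_P(W_i\ne0)\le5\alpha,
\]
the second bound following from the first. So we again obtain \eqref{eq:tail} with $\beta=11\alpha$. Since $\log(1/\beta)\ge p$, the $L^p$ norm of the sum in \eqref{eq:tail} is at most $\{\log(5/\beta)+p\}/\tau\le Cr$.

Let $N_i$ be the number of indices $j\ne i$ with $W_j\ne0$. It is independent of $W_i$, and $\E_Pe^{pN_i}\le\exp(5\alpha e^p)\le2$. By H\"older's inequality,
\[
\E_P\Big|\sum_iW_i\Big|^p\le\sum_i\E_P\big[|W_i|^p(1+N_i)^{p-1}\big]\le10(3r)^p .
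\]
The triangle inequality completes the proof, with $v_i=m_i+\tilde v_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prp:trade} and of Theorem \ref{th:main} iii)}\label{app:trade}

\begin{lem}\label{lem:net}
Let $(v^\gamma)$ be a net such that $\limsup_\gamma\E_P\{v_i^\gamma(X_i)-Y_i\}^2<\infty$ for all $i$ and all $P\in\cP$. Then there are $v$ and a subnet along which $v_i^\gamma(X_i)-Y_i\to v_i(X_i)-Y_i$ weakly in $L^2(P_i)$, for all $i$ and all $P\in\cP$.
\end{lem}

\begin{proof}
Pass to a universal subnet and fix $i$. For each $P$ the subnet is eventually bounded in $L^2(P_i)$, so it converges weakly. The square integrable variables of the form $f(X_i)-Y_i$ make up a closed affine subspace. The limit is therefore $f^P(X_i)-Y_i$ for some function $f^P$.

Let $A_P$ be the set where the density of $X_i$ under $P$ is positive. If $P''=(P+P')/2$, then weak convergence in $L^2(P_i'')$ implies weak convergence in $L^2(P_i)$ and in $L^2(P_i')$. Hence $f^P=f^{P''}=f^{P'}$ $\lambda_i$-a.e.\ on $A_P\cap A_{P'}$.

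Choose a sequence $(P^l)$ that maximizes $\lambda_i(\bigcup_lA_{P^l})$. This union contains every $A_P$ up to a null set. Define $v_i(x)=f^{P^l}(x)$ for the first $l$ with $x\in A_{P^l}$, and $v_i=0$ off the union. Then $v_i=f^P$ $\lambda_i$-a.e.\ on $A_P$, for every $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:trade}]
By scaling, let $r=1$. Write $D=\hat S-S_n$, $g=\arcsin(\eta)/\eta$ and $A=1/\eta+Mg^2$. Set
\[
\mu(v,P)=\sum_i\E_P\{v_i(X_i)-Y_i\},\qquad V(v,P)=\sum_i\Var_P\{v_i(X_i)-Y_i\}.
\]
The bias $\mu$ is affine in each argument. The variance $V$ is convex in $v$ and concave in $P$.

Fix $P^0\in\cP$ and a finite set $\mathcal F\subseteq\cP$ containing it. Let $\bar P\in\cP$ be the average of $\mathcal F$, and let $\mathcal V$ be the convex set of $v$ with $v_i(X_i)-Y_i\in L^2(\bar P_i)$ for all $i$. For $v\in\mathcal V$ and $P^\pm$ in the convex hull $\mathrm{co}\,\mathcal F$, define
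\[
\Psi(v;P^+,P^-)=\frac{\mu(v,P^+)-\mu(v,P^-)}2+M\,\frac{V(v,P^+)+V(v,P^-)}2 .
\]

\emph{Step 1: a rule for two laws.} For $t\in[-1,1]$ let $P^{(t)}=\frac{1+t}2P^++\frac{1-t}2P^-$, and define
\[
v_i^{(t)}(x_i)=\int\Big\{\hat S(x_{1:n})-\sum_{j\ne i}y_j\Big\}\prod_{j\ne i}P_j^{(t)}(\dd x_j,\dd y_j).
\]
Each $P_j^\pm$ is at most a constant multiple of $\bar P_j$, and $\E_{\bar P}D^2\le1$. By Fubini's theorem and Jensen's inequality, $v^{(t)}$ is well defined, belongs to $\mathcal V$, and is a polynomial in $t$.

Under $P^{(t)}$ we have $\E[D\mid X_i,Y_i]=v_i^{(t)}(X_i)-Y_i$. After centering, these are the projections of $D$ on mutually orthogonal subspaces. Bessel's inequality gives $V(v^{(t)},P^{(t)})\le\Var D\le1$. Writing $V_t^\pm=V(v^{(t)},P^\pm)$, concavity yields
\begin{equation}\label{eq:conc}
\frac{1+t}2V_t^++\frac{1-t}2V_t^-\le1 .
\end{equation}
The polynomial $F(t)=\E_{P^{(t)}}D$ satisfies $|F|\le1$. Differentiating one factor of the product law at a time,
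\[
F'(t)=\tfrac12\{\mu(v^{(t)},P^+)-\mu(v^{(t)},P^-)\}.
\]

Let $\langle\cdot\rangle$ denote the uniform average over $t\in[-\eta,\eta]$, and put $\bar v=\langle v^{(t)}\rangle\in\mathcal V$. The first term of $\Psi(\bar v;P^+,P^-)$ is $\{F(\eta)-F(-\eta)\}/(2\eta)\le1/\eta$. By the Minkowski and Cauchy--Schwarz inequalities,
\[
V(\bar v,P^\pm)\le\Big\langle\sqrt{V_t^\pm}\Big\rangle^2\le\Big\langle\frac{1\mp t}{\sqrt{1-t^2}}\Big\rangle\Big\langle\frac{(1\pm t)V_t^\pm}{\sqrt{1-t^2}}\Big\rangle=g\,\Big\langle\frac{(1\pm t)V_t^\pm}{\sqrt{1-t^2}}\Big\rangle .
\]
Averaging over the two signs and using \eqref{eq:conc}, we obtain $\Psi(\bar v;P^+,P^-)\le A$.

\emph{Step 2: a rule for finitely many laws.} Apply the minimax theorem to $-\Psi$, with $(\mathrm{co}\,\mathcal F)^2$ as the compact set. For each $\varepsilon\in(0,1)$ it gives $v\in\mathcal V$ with
\[
\tfrac12\max_P\{\mu(v,P)+MV(v,P)\}+\tfrac12\max_P\{-\mu(v,P)+MV(v,P)\}\le A+\varepsilon,
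\]
where $P$ ranges over $\mathrm{co}\,\mathcal F$. Adding a constant to $v_1$ makes the two maxima equal, and then
\begin{equation}\label{eq:fin}
|\mu(v,P)|+MV(v,P)\le A+\varepsilon,\qquad P\in\mathrm{co}\,\mathcal F .
\end{equation}
Next add to the $v_i$'s constants with zero sum, so that $\E_{P^0}\{v_i(X_i)-Y_i\}$ does not depend on $i$. This preserves \eqref{eq:fin}, and each of these means is then at most $A+1$ in absolute value. Moreover,
\[
\tfrac14\big[(\E_P-\E_{P^0})\{v_i(X_i)-Y_i\}\big]^2\le V\big(v,(P+P^0)/2\big).
\]
For $P\in\mathcal F$, the second moment $\E_P\{v_i(X_i)-Y_i\}^2$ is therefore bounded by a constant that depends only on $A$ and $M$.

\emph{Step 3: all laws.} Direct the pairs $(\mathcal F,\varepsilon)$ by increasing $\mathcal F$ and decreasing $\varepsilon$, and apply Lemma~\ref{lem:net}. Means are weakly continuous and variances are weakly lower semicontinuous. The limit thus satisfies $|\mu(v,P)|+MV(v,P)\le A$ on all of $\cP$. In the homogeneous case, replacing each $v_i$ by $n^{-1}\sum_jv_j$ preserves $\mu$ and does not increase $V$.
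\end{proof}

For Theorem~\ref{th:main} iii), take $\eta=\sqrt3/2$ and $M=1/2$. Then $A=2/\sqrt3+2\pi^2/27<2$. Hence $|\mu|\le2$ and $\mu^2+V\le\mu^2+4-2|\mu|\le4$. \qed

\subsection{Proofs of Theorem \ref{th:int} and Propositions \ref{prp:comp} and \ref{prp:int}}\label{app:int}

\begin{proof}[Proof of Proposition \ref{prp:comp}]
Use the homogeneous versions of Lemmas~\ref{lem:pilot} and~\ref{lem:cal}, and evaluate their conclusions at point masses. For every $\theta$,
\[
\E_\theta\ell(|Y-m(X)|)\le\frac{2c}n,\qquad\E_\theta e^{\tau\{\tilde Y-\tilde v(X)\}}\le1,\qquad\E_\theta e^{\tau\{\tilde v(X)-\tilde Y\}}\le(4/\beta)^{1/n}.
\]
Summing the first bound, and multiplying the others by successive conditioning, recovers \eqref{eq:tail} and the bounds on the $W_i$'s for parameters chosen sequentially. This gives part i). For constant parameters the units are independent, so the proof of part ii) applies as well.

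For part iii), compare constants $\theta_{1:n}$ with i.i.d.\ draws from $n^{-1}\sum_i\delta_{\theta_i}$. The error $\sum_i\{v(X_i)-Y_i\}$ has the same mean in both cases, and its variance is no larger for the constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:int}]
Apply Lemma~\ref{lem:cal} with $\beta=2\alpha$ and with $s+B$ in place of $s$. The statistic $U=\hat S_n^v+\tau^{-1}\log(2/\alpha)$ is separable. By Markov's inequality,
\[
\PP_P(U<S_n)\le\alpha/2\quad(P\in\cP),\qquad\PP_Q\big(U>S_n+\tau^{-1}\log(8/\alpha^3)\big)\le\alpha/2\quad(Q\in\cP_0).
\]
Also $\tau^{-1}\log(8/\alpha^3)\le C(s+B)$. The lower endpoint comes from the same argument applied to $-Y_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:int}]
Coverage follows from successive conditioning and Markov's inequality. For the length, apply the homogeneous version of Lemma~\ref{lem:cal} with $\cP_0=\cP$, $\beta=\alpha$, and $2s+B$ in place of $s$. Its conclusions at point masses give $H(v,\tau)\le\tau^{-1}\log(8/\alpha^2)\le C(s+B)$.
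\end{proof}

\section{Proofs of Section \ref{sec3}}\label{app:asy}

\subsection{Proof of Theorem \ref{th:asy}}

Fix $\varepsilon>0$. Apply Proposition~\ref{prp:trade} at sample size $N$, with $r^2$ close to $R_N$. First take $\eta$ small and then $M$ large; alternatively, take $\eta=1$ and $M$ small. This gives functions $v_N$ and $v_N'$, and a constant $C_\varepsilon$ depending only on $\varepsilon$, such that
\begin{align}
\sigma^2(v_N)&\le(1+\varepsilon)R_N/N,& b(v_N)^2&\le C_\varepsilon R_N/N^2,\label{eq:v1}\\
\sigma^2(v'_N)&\le C_\varepsilon R_N/N,& b(v'_N)^2&\le(1+\varepsilon)R_N/N^2.\label{eq:v2}
\end{align}
For any $v$ we also have
\begin{equation}\label{eq:up}
R_n\le R_n^{u,v}\le n^2b(v)^2+n\sigma^2(v).
\end{equation}

i) By \eqref{eq:up}, $R_n\le n\sigma_*^2$. Suppose that $R_N/N\to c<\infty$ along a subsequence. Then $b(v_N)\to0$ along it. Lemma~\ref{lem:net}, applied to a single unit, gives $v$ with $b(v)=0$ and $\sigma^2(v)\le(1+\varepsilon)c$. As $\varepsilon$ is arbitrary, $\sigma_*^2\le c$.

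ii) By \eqref{eq:up}, $\limsup_n\sqrt{R_n}/n\le b_*$. By \eqref{eq:v2}, $b_*^2\le(1+\varepsilon)R_N/N^2$ for every $N$.

iii) Let $m$ be a positive integer. If $R_n/n$ is slowly varying, use $v_N$ with $N=mn$ in \eqref{eq:up}. This gives
\[
\limsup_nR_n^{u,v}/R_n\le1+\varepsilon+C_\varepsilon/m .
\]
If $R_n/n^2$ is slowly varying, $v_N'$ with $N=\lfloor n/m\rfloor$ gives the same bound. Let $m\to\infty$ and then $\varepsilon\to0$. \qed

\subsection{Proof of Theorem \ref{th:reg}}

The risk of an estimate at $G$ is its regret plus $n\E_G\Var_G(u\mid X)$, and this last term is at most $nR_1$. Hence $R_n-nR_1\le\mathrm{Reg}_n\le R_n$, which settles the case $\sigma_*^2=\infty$.

In the remaining case, take $v$ with $b(v)=0$ and $\sigma^2(v)<\infty$. Suppose that, along a subsequence, there are estimates $\hat S$ with worst-case regret at most $cn$. By Theorem~\ref{th:asy} i) it suffices to show that $c\ge\sigma^2(v)$. The argument is a minimax form of the information bound of \citet{Zha05}.

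Fix $\theta_0\in\Theta$ and $\varepsilon\in(0,1)$, and let $G=(1-\varepsilon)\delta_{\theta_0}+\varepsilon G_1$. For a bounded function $a(\theta)$ with $\int a\,\dd G=0$ and for small $t$, let $\dd G^t=(1+ta)\,\dd G$. Put $q(x)=\E_G[a(\theta)\mid X=x]$. The score of one observation at $t$ is $q_t=q/(1+tq)$, which is bounded. The function
\[
F(t)=\E_{G^t}\Big\{\hat S-\sum_iv(X_i)\Big\}=\E_{G^t}\{\hat S-\hat S_n(G^t)\}
\]
satisfies $|F|\le\sqrt{cn}$. Differentiating its first expression gives
\[
F'(t)=\E_{G^t}\Big[\{\hat S-\hat S_n(G^t)\}\sum_iq_t(X_i)\Big]-n\,\E_{G^t}[(v-u_{G^t})q_t].
\]
By the mean value theorem, $|F'(t)|\le2\sqrt c\,n^{3/4}$ for some $t\in[0,n^{-1/4}]$. At that $t$, the Cauchy--Schwarz inequality gives
\[
|\E_{G^t}[(v-u_{G^t})q_t]|\le(c\,\E_{G^t}q_t^2)^{1/2}+2\sqrt c\,n^{-1/4}.
\]
Since $u$ is bounded, $u_{G^t}\to u_G$ uniformly as $t\to0$. Therefore $|\E_G[(v-u_G)q]|\le(c\,\E_Gq^2)^{1/2}$.

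A centered square integrable $f(X)$ that is orthogonal to all such $q$ has $\E_\theta f=0$ for $G$-a.e.\ $\theta$, so it vanishes by $(\mathcal A3)$. The functions $q$ are thus dense among centered functions, and
\[
c\ge\E_G(v-u_G)^2\ge(1-\varepsilon)\E_{\theta_0}(v-u_G)^2 .
\]
As $\varepsilon\to0$, $u_G(X)\to u(X,\theta_0)$ almost surely under $\theta_0$. Fatou's lemma gives $c\ge\E_{\theta_0}(v-u)^2$. The supremum of the right side over $\theta_0$ is $\sigma^2(v)$. \qed

\section{Proofs of Sections \ref{sec4} and \ref{sec5}}

\subsection{Proof of Theorem \ref{th:poi}}\label{app:poi}

Here constants may depend on $h$ and $u$. Let $(e_j)_{j\ge0}$ be the orthonormal basis of Charlier polynomials for the Poisson law of mean $h$. Their generating function is
\[
\frac{k(x\mid\theta)}{k(x\mid h)}=e^{h-\theta}(\theta/h)^x=\sum_{j\ge0}\frac{(\theta-h)^j}{\sqrt{h^jj!}}\,e_j(x).
\]
If $v=\sum_jc_je_j$, then $\psi(\theta)=\E_\theta v(X)=\sum_jc_j(\theta-h)^j/\sqrt{h^jj!}$. So square integrable functions $v$ correspond exactly to entire $\psi$ with $\|\psi\|_h<\infty$, and $\Var_hv=\|\psi\|_h^2$. Since $k(x\mid\theta)\le e^hk(x\mid h)$ on $[0,h]$, we have
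\begin{equation}\label{eq:char}
b(v)=\|\bar u-\psi\|_\infty,\qquad\|\psi\|_h-\sup|u|\le\sigma(v)\le e^{h/2}\|\psi\|_h+\sup|u| .
\end{equation}
Together with \eqref{eq:v1}, \eqref{eq:up} and $R_n\ge cn$, this gives $R_n\asymp n+K_n^2$. Theorem~\ref{th:reg} gives $\mathrm{Reg}_n\sim R_n$. Parts i) and iii) follow from \eqref{eq:char} and Theorem~\ref{th:asy}, because the functions $\psi$ are continuous and include all polynomials.

For the upper bound in ii), let $0<\gamma<\min\{1/2,1/\rho\}$; if $\rho=\infty$, use $R_n\le n^2R_1$ instead. The Taylor coefficients of $\bar u$ at $h$ are $O((j!)^{-\gamma})$. Let $d$ be the largest integer with $d!\le n$, so that $d!=n^{1-o(1)}$ and $C^d=n^{o(1)}$. The Taylor polynomial $\psi$ of degree $d$ satisfies
\[
\|\bar u-\psi\|_\infty\le n^{-\gamma+o(1)},\qquad\|\psi\|_h^2\le C\sum_{j\le d}h^j(j!)^{1-2\gamma}\le n^{1-2\gamma+o(1)} .
\]
Hence $R_n\le n^{2-2\gamma+o(1)}$.

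Conversely, suppose that $K_n\le n^{1-\gamma}$ for all large $n$, with $0<\gamma\le1/2$. For $n=d!$, choose $\psi$ with $\|\bar u-\psi\|_\infty\le2n^{-\gamma}$ and $\|\psi\|_h\le2n^{1/2-\gamma}$. Let $p_d$ be its Taylor polynomial of degree $d$ at $h$. By the Cauchy--Schwarz inequality,
\[
\|\bar u-p_d\|_\infty\le2n^{-\gamma}+\|\psi\|_h\Big(\sum_{j>d}\frac{h^j}{j!}\Big)^{1/2}\le C^d(d!)^{-\gamma}.
\]
A polynomial $p$ of degree at most $d$ satisfies Bernstein's growth bound $|p(z)|\le\{C(1+|z|)\}^d\|p\|_\infty$ for $z\in\mathbb C$. The series $\sum_d(p_{d+1}-p_d)$ is therefore dominated by $\sum_d\{C(1+|z|)\}^{d+1}(d!)^{-\gamma}$. So $p_d$ converges to an entire function of order at most $1/\gamma$, which extends $\bar u$. Thus $\gamma\le1/\rho$. Together with $R_n\ge cn$, this proves the lower bound. \qed

\subsection{Proof of Proposition \ref{prp:four}}\label{app:four}

It suffices to find $R_n$. The claims on $R_n^{u,v}$ and $\mathrm{Reg}_n$ then follow from Theorem~\ref{th:asy} iii) and Theorem~\ref{th:reg}.

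\emph{First and fourth rows.} Equation \eqref{eq:uv} is solved by $v(x)=xI(x\le\kappa+1)$ and by $v=1/2$, respectively. These solutions are unique by completeness. The identity $\E_\theta Xf(X)=\theta\E_\theta f(X+1)$ gives $\E_\theta(v-u)^2=\theta\PP_\theta(X\le\kappa)+\theta^2\PP_\theta(X=\kappa)$ in the first case. The variance is $1/4$ in the other. Apply Theorem~\ref{th:asy} i).

\emph{Second row.} The function $\bar u(\theta)=\PP_\theta(X>\theta)$ is right continuous. Its only discontinuities are jumps of size $e^{-j}j^j/j!$ at the positive integers $j\le h$, and the largest is $1/e$. Its distance from the continuous functions is therefore $1/(2e)$. Apply Theorem~\ref{th:poi} iii).

\emph{Third row.} Let $\phi$ be the standard Gaussian density, and let $\xi=(\theta-X)I(X\le\kappa)$. Then $\E_\theta\xi=\phi(\theta-\kappa)$ and $\E_\theta\xi^2\le1$. Subtracting the observable term $XI(X\le\kappa)$ from $u$ and translating, we may take $u=\xi$ and $\kappa=0$.

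For the upper bound let $v(x)=\sin(\Omega x)/(\pi x)$ with $\Omega^2=\log n$, which corresponds to \eqref{eq:sinc}. Fourier inversion and Plancherel's identity give
\[
b(v)\le\frac1\pi\int_\Omega^\infty e^{-t^2/2}\dd t\le\frac1{\pi\Omega\sqrt n},\qquad\E_\theta v^2\le\frac{\phi(0)\,\Omega}\pi .
\]
By \eqref{eq:up}, $R_n\le(1+o(1))\,n\,\phi(0)\sqrt{\log n}/\pi$, and $\phi(0)/\pi=(2\pi^3)^{-1/2}$.

For the lower bound, fix $\varepsilon\in(0,1)$ and take $v=v_n$ from \eqref{eq:v1}. Now let $\Omega^2=(1-\varepsilon)\log n$. By the upper bound, $b(v)\le n^{-1/2+o(1)}$ and
\begin{equation}\label{eq:loc}
\sup_\theta(\E_\theta v^2)^{1/2}\le\sigma(v)+b(v)+1=O(\sqrt\Omega).
\end{equation}
Let $g$ be a smooth even function supported in $[-1,1]$, with $\int g>0$. Let $q$ and $\nu$ be the functions with Fourier transforms $\hat q(t)=g(t/\Omega)$ and $\hat\nu(t)=g(t/\Omega)e^{t^2/2}$. Then $q=\phi*\nu$ and
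\[
\|\nu\|_1\le C(\|\hat\nu\|_2+\|\hat\nu'\|_2)\le n^{(1-\varepsilon)/2+o(1)}.
\]
Since $|\E_\theta v-\phi(\theta)|\le b(v)$, it follows that
\[
\int vq=\int(\E_\theta v)\,\nu(\theta)\,\dd\theta=\int\phi\nu+o(1)=q(0)+o(1).
\]
We have $|q(x)|\le C_g/(\Omega x^2)$. By \eqref{eq:loc}, the integral of $|v|$ over unit intervals is uniformly $O(\sqrt\Omega)$. Hence the region $|x|>\varepsilon$ contributes $o(1)$ to $\int vq$. The Cauchy--Schwarz inequality on $[-\varepsilon,\varepsilon]$ now gives
\[
\E_0v^2\ge\phi(\varepsilon)\,\frac{\{q(0)+o(1)\}^2}{\|q\|_2^2}=(1+o(1))\,\phi(\varepsilon)\,\frac{\Omega\,(\int g)^2}{2\pi\int g^2}.
\]
Combine this with \eqref{eq:loc} and $\sigma^2(v)\le(1+\varepsilon)R_n/n$. Letting $g$ approach the indicator of $[-1,1]$, and then $\varepsilon\to0$, gives the matching lower bound. \qed

\subsection{Proof of Proposition \ref{prp:g}}\label{app:g}

Let $M$ be a large multiple of $\pi$, let $m$ be a large integer, and put $a=e^{-9/2}$. For $j=1,\dots,m$ define
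\[
\chi_j(x)=(1-|x/M-2j|)_+,\qquad v_j(x)=\chi_j(x)\sin3x,\qquad u_j(\theta)=\E_\theta v_j(X).
\]
The tents $\chi_j$ do not overlap, so $\sum_j|\chi_j(x)-\chi_j(\theta)|\le|x-\theta|/M$. Since $\E_\theta\sin3X=a\sin3\theta$,
\begin{equation}\label{eq:tent}
\sum_j|u_j(\theta)-a\chi_j(\theta)\sin3\theta|\le1/M,\qquad\sum_j|u_j(\theta)|\le a+1/M .
\end{equation}
For signs $\zeta\in\{-1,1\}^m$ take the utility $u^\zeta=\sum_j\zeta_ju_j$. Then $\sum_j\zeta_jv_j$ solves \eqref{eq:uv} and is bounded by $1$. Hence $|u^\zeta|\le1$, and the ``$u,v$'' estimate has risk at most $n$.

Define the prior $G^\zeta$ by drawing a label $l$ uniformly from $\{1,\dots,m\}$, and then $\theta$ from the density $\phi(\theta-2Ml)(1+\zeta_l\sin3\theta)$. With $Z$ standard Gaussian, \eqref{eq:tent} gives
\[
n^{-1}\E_{G^\zeta}S_n=a\,\E\sin^23Z+O(1/M)=a(1-e^{-18})/2+O(1/M).
\]
Given the label $l$, the density of $X$ is that of $N(2Ml,2)$ multiplied by $1+\zeta_lr_l(x)$. Here $r_l(x)$ is the mean of $\sin3\theta$ under a Gaussian law of variance $1/2$, so $|r_l|\le e^{-9/4}$.

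Now draw $\zeta$ uniformly. The $n$ labels are independent of $\zeta$, and they are distinct with probability at least $1-n^2/m$. On that event, the conditional mean of each $\zeta_j$ given the data and the labels is at most $e^{-9/4}$ in absolute value. The plug-in estimate is
\[
\hat S_n(\hat G)=\sum_i\sum_j\zeta_jw_{ij},\qquad w_{ij}=\int u_j(\theta)\,\hat G(\dd\theta\mid X_i).
\]
The $w_{ij}$ are functions of the data, and $\sum_j|w_{ij}|\le a+1/M$. Therefore
\[
n^{-1}\E\hat S_n(\hat G)\le(a+1/M)(e^{-9/4}+n^2/m).
\]
Since $e^{-9/4}<0.11$, we have $\E\{S_n-\hat S_n(\hat G)\}\ge an/3$ for $M$ and $m$ large. This inequality holds for at least one fixed $\zeta$, and Jensen's inequality completes the proof. \qed

\begin{thebibliography}{99}

\bibitem[Armstrong and Koles\'ar(2018)]{AK18}
\textsc{Armstrong, T.B. and Koles\'ar, M.} (2018). Optimal inference in a class of regression models. \textit{Econometrica} \textbf{86}, 655--683.

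\bibitem[Cai and Low(2004)]{CL04}
\textsc{Cai, T.T. and Low, M.G.} (2004). An adaptation theory for nonparametric confidence intervals. \textit{Ann. Statist.} \textbf{32}, 1805--1840.

\bibitem[Donoho(1994)]{Don94}
\textsc{Donoho, D.L.} (1994). Statistical estimation and optimal recovery. \textit{Ann. Statist.} \textbf{22}, 238--270.

\bibitem[Donoho and Liu(1991)]{DL91}
\textsc{Donoho, D.L. and Liu, R.C.} (1991). Geometrizing rates of convergence, II. \textit{Ann. Statist.} \textbf{19}, 633--667.

\bibitem[Efron(2014)]{Efr14}
\textsc{Efron, B.} (2014). Two modeling strategies for empirical Bayes estimation. \textit{Statist. Sci.} \textbf{29}, 285--301.

\bibitem[Fan(1953)]{Fan53}
\textsc{Fan, K.} (1953). Minimax theorems. \textit{Proc. Natl. Acad. Sci. U.S.A.} \textbf{39}, 42--47.

\bibitem[Favaro and Fortini(2026)]{FF26}
\textsc{Favaro, S. and Fortini, S.} (2026). Quasi-Bayes empirical Bayes estimation of sums of random variables. \textit{Preprint arXiv:2606.21707}.

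\bibitem[Favaro et al.(2026)]{FFJ26}
\textsc{Favaro, S., Fortini, S. and Jana, S.} (2026). Poisson empirical Bayes estimation of sums of random variables via minimum-distance methods. \textit{Preprint arXiv:2610.07190}.

\bibitem[H\'ajek(1968)]{Haj68}
\textsc{H\'ajek, J.} (1968). Asymptotic normality of simple linear rank statistics under alternatives. \textit{Ann. Math. Statist.} \textbf{39}, 325--346.

\bibitem[Ignatiadis and Wager(2022)]{IW22}
\textsc{Ignatiadis, N. and Wager, S.} (2022). Confidence intervals for nonparametric empirical Bayes analysis. \textit{J. Am. Statist. Assoc.} \textbf{117}, 1149--1166.

\bibitem[Juditsky and Nemirovski(2009)]{JN09}
\textsc{Juditsky, A.B. and Nemirovski, A.S.} (2009). Nonparametric estimation by convex programming. \textit{Ann. Statist.} \textbf{37}, 2278--2300.

\bibitem[Kim(2014)]{Kim14}
\textsc{Kim, A.K.H.} (2014). Minimax bounds for estimation of normal mixtures. \textit{Bernoulli} \textbf{20}, 1802--1818.

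\bibitem[Ledoux and Talagrand(1991)]{LT91}
\textsc{Ledoux, M. and Talagrand, M.} (1991). \textit{Probability in Banach spaces}. Springer.

\bibitem[Lepski et al.(1999)]{LNS99}
\textsc{Lepski, O., Nemirovski, A. and Spokoiny, V.} (1999). On estimation of the $L_r$ norm of a regression function. \textit{Probab. Theory Related Fields} \textbf{113}, 221--253.

\bibitem[Polyanskiy and Wu(2019)]{PW19}
\textsc{Polyanskiy, Y. and Wu, Y.} (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. \textit{Preprint arXiv:1902.05616}.

\bibitem[Robbins(1977)]{Rob77}
\textsc{Robbins, H.} (1977). Prediction and estimation for the compound Poisson distribution. \textit{Proc. Natl. Acad. Sci. U.S.A.} \textbf{74}, 2670--2671.

\bibitem[Robbins(1988)]{Rob88}
\textsc{Robbins, H.} (1988). The $u,v$ method of estimation. In \textit{Statistical Decision Theory and Related Topics IV}. Springer.

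\bibitem[Robbins and Zhang(2000)]{RZ00}
\textsc{Robbins, H. and Zhang, C.-H.} (2000). Efficiency of the $u,v$ method of estimation. \textit{Proc. Natl. Acad. Sci. U.S.A.} \textbf{97}, 12976--12979.

\bibitem[Valiant and Valiant(2011)]{VV11}
\textsc{Valiant, G. and Valiant, P.} (2011). The power of linear estimators. In \textit{Proc. 52nd IEEE Symposium on Foundations of Computer Science}, 403--412.

\bibitem[van der Vaart(1991)]{vdV91}
\textsc{van der Vaart, A.W.} (1991). On differentiable functionals. \textit{Ann. Statist.} \textbf{19}, 178--204.

\bibitem[Zhang(2005)]{Zha05}
\textsc{Zhang, C.-H.} (2005). Estimation of sums of random variables: examples and information bounds. \textit{Ann. Statist.} \textbf{33}, 2022--2041.

\end{thebibliography}
\end{document}
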